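\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mB}{\mathcal B}
\newcommand{\mH}{\mathcal H}
\newcommand{\mM}{\mathcal M}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S}
\newcommand{\mV}{\mathcal V}
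\newcommand{\mW}{\mathcal W}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\MU}{\mathsf{MU}}
\newcommand{\HZ}{\mathsf H\mathbb Z}
\newcommand{\cell}{\mathrm{cell}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tM}{\widetilde M}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hW}{\widehat W}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A topological model for cellular motivic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $\ell$ we describe the $\ell$-adic homotopy theory of complex motivic spaces built from the spheres $S^{m,w}$ with $w\ge2$ and $m-w\ge2$ in terms of complex cobordism alone. It is the $\ell$-adic homotopy theory of algebras over the natural operations on the spaces $\Omega^{w+2}\tau_{\ge2w}W$, where $W$ runs through the $\ell$-complete Wilson spaces. This is an unstable version of the theorem of Gheorghe--Isaksen--Krause--Ricka and Pstr\k{a}gowski.

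We obtain topological formulas for the completed unstable motivic homotopy groups of $\bA^n\setminus0$ for $n\ge3$ and of $BSL_n$ in all bidegrees. We also show that the model determines the mod $\ell$ homotopy groups of a cellular space over every complex function field.
\end{abstract}

\tableofcontents

\section{Introduction}

After completion at a prime, cellular motivic spectra over $\bC$ can be described without algebraic geometry. This theorem of Gheorghe--Isaksen--Krause--Ricka \cite{GIKR} and Pstr\k{a}gowski \cite{Pst} explains why motivic calculations say so much about the classical stable stems. Heine \cite{Hei} isolated the part of it that holds over every base: cellular motivic spectra are the modules over the graded ring formed by the mapping spectra between motivic spheres. What is special to $\bC$ is that the completion of this ring is given in weight $w$ by the completion of $\Tot\tau_{\ge2w}\MU^{\wedge\bullet+1}$.

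Geometric problems, such as the classification of vector bundles on affine varieties, are governed by motivic spaces. Spectra control these only in the range of the suspension theorem of Asok--Bachmann--Hopkins \cite{ABH}. Here we give a topological description of cellular motivic spaces that is valid beyond any stable range.

Fix a prime $\ell$. Let $\mH^\cell$ be the $\infty$-category of pointed motivic spaces over $\bC$ generated under colimits by the spheres $S^{m,w}=S^{m-w}\wedge\Gm^{\wedge w}$ with $w\ge2$ and $m-w\ge2$. These two bounds are the hypotheses of the suspension theorem, and we make no claim about spheres outside them. The bigraded homotopy groups of a pointed motivic space $Y$ are the homotopy groups of the spaces
$$\Gamma_wY:=\Map_*(\Gm^{\wedge w},Y).$$
A map in $\mH^\cell$ is an \emph{$\ell$-equivalence} if it induces an isomorphism on the mod $\ell$ homology of $\Gamma_w$ for all $w\ge2$. It is equivalent to ask for mod $\ell$ homology isomorphisms on the sections over all function fields (Corollary \ref{leq}).

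On the topological side, a \emph{Wilson space} will be a pointed space of the form
$$\prod_{n\ge2}\big((\Omega^\infty\Sigma^{2n}\MU)^\wedge_\ell\big)^{a_n},\qquad a_n\in\mathbb N.$$
Let $\mW$ be the $\infty$-category of Wilson spaces and \emph{all} pointed maps between them. Let $\Theta$ be the $\infty$-category whose objects are the finite products of the functors
$$W\longmapsto\Omega^{w+2}\tau_{\ge2w}W,\qquad w\ge2,$$
from $\mW$ to spaces, and whose morphisms are all natural transformations. A \emph{$\Theta$-algebra} is a functor $A$ from $\Theta$ to spaces that preserves finite products. Its value on $\Omega^{w+2}\tau_{\ge2w}$ is the double loop space of a simply connected space $A_w$. Thus a $\Theta$-algebra is a graded space with operations. A map of $\Theta$-algebras is an \emph{$\ell$-equivalence} if it induces an isomorphism on the mod $\ell$ homology of every $A_w$.

\begin{theorem}[Theorem \ref{main}]\label{I1}
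There is an equivalence of $\infty$-categories
$$\mH^\cell[\ell\text{-equivalences}^{-1}]\simeq\Alg_\Theta[\ell\text{-equivalences}^{-1}].$$
If $Y$ corresponds to $A$, then $\Gamma_wY$ and $A_w$ have the same $\ell$-completion.
\end{theorem}

The proof computes the maps between motivic spheres. Write $\widehat\pi_{m,w}Y:=\pi_{m-w}(\Gamma_wY)^\wedge_\ell$. For a pointed space $K$ let $RK:=\Omega^\infty(\MU\wedge K)$, so that $R^{\bullet+1}K$ is the unstable Adams--Novikov resolution of Bendersky--Curtis--Miller \cite{BCM}.

\begin{theorem}[Corollary \ref{groups}]\label{I2}
Let $m\ge w\ge0$.
\begin{enumerate}
\item If $b+2\le a\le2b$, then
$$\widehat\pi_{m,w}S^{a,b}\cong\pi_0\Nat_\mW(\Omega^a\tau_{\ge2b},\,\Omega^m\tau_{\ge2w}).$$
\item If $Y$ is $S^{2n,n}$ or $BSL_n$ for $n\ge2$, and $K$ is its Betti realization, then
$$\widehat\pi_{m,w}Y\cong\pi_m\Tot\tau_{\ge2w}(R^{\bullet+1}K)^\wedge_\ell.$$
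\end{enumerate}
\end{theorem}

The first formula applies to $\bA^n\setminus0\simeq S^{2n-1,n}$ for $n\ge3$. The second one is the unstable counterpart of the formula recalled in the first paragraph.

Obstruction theory needs homotopy sheaves and not only homotopy groups. The values of a cellular space on function fields are determined by the model and by Milnor $K$-theory.

\begin{theorem}[Theorem \ref{fields}]\label{I3}
Let $Y$ be an object of $\mH^\cell$ or $BSL_n$. Let $k$ be a finitely generated field over $\bC$ and $\mB$ a basis of $K^M_*(k)/\ell$ consisting of symbols. Then $\Omega Y(k)$ has the same $\ell$-completion as the weak product of the spaces $\Omega\Gamma_{|\beta|}Y$ for $\beta\in\mB$. In particular, for $i\ge4$,
$$\pi_i(Y(k);\ZZ/\ell)\cong\bigoplus_{\beta\in\mB}\pi_i(\Gamma_{|\beta|}Y;\ZZ/\ell).$$
\end{theorem}

For the sphere spectrum a formula of this kind is due to Bachmann--Burklund--Xu \cite[Theorem 1.1]{BBX}.

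The idea of resolving a motivic space by the spaces $\Omega^\infty\Sigma^{2n,n}\MGL$ and comparing with the classical Adams--Novikov resolution comes from the program of Asok, Fasel and Hopkins on vector bundles over cellular varieties; see \cite[5.3.5]{AF}. That program rests on Hopkins' Wilson space hypothesis \cite[Conjecture 1.6]{BEHKSY}, the motivic analogue of Wilson's theorem \cite{Wil}, which says that these spaces have pure Tate motives. For the current state of such comparison problems we refer to the survey \cite{ABH2}, and for related work of Bachmann and Hopkins to \cite[\S1.5]{BH} and the references there.

We need the hypothesis only on the level of slices, and prove that form in the appendix to keep the article self-contained. We claim no priority for it, nor for the agreement with classical homotopy groups in the range $m\ge2w-1$ (Corollary \ref{range}). What is new, to our knowledge, is the description of the whole homotopy theory, including the part on which Betti realization is not faithful.

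Two formal ideas are also borrowed. Completions with respect to a class of test objects were studied by Bousfield \cite{Bou}. Product-preserving functors serve as deformations of homotopy theories in \cite{Pst} and \cite{Bal}.

\subsection{Overview}

Section \ref{sec2} shows that $\mH^\cell$ is freely generated under sifted colimits by the finite wedges of the spheres $S^{w+2,w}$ (Corollary \ref{proj}). This takes the place of the description of cellular spectra as modules. We then study how the slices of motives behave in fiber sequences.

The generators $S^{m,w}=S^{w+2,w}$ satisfy $m\le2w$. In Section \ref{sec3} we show that a space whose motive has cells only in this region is $\ell$-adically the limit of a tower whose layers are iterated loop spaces of motivic Wilson spaces (Proposition \ref{tower}). We deduce that maps into it are natural transformations between functors on $\mW$ (Theorem \ref{resolve}).

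Section \ref{sec4} combines the two descriptions, by colimits and by limits, and proves the theorems above.

\subsection{Notation and Terminology}

\begin{itemize}
\item $\mS$ is the $\infty$-category of spaces. $\mH$, $\mH_*$ and $\SH$ are those of motivic spaces, pointed motivic spaces and motivic spectra over $\bC$. We write $\map$ for mapping spectra and $Q=\Omega^\infty\Sigma^\infty$.

\item $\DM$ is the $\infty$-category of $\HZ$-modules in $\SH$. Its objects are called motives. We put $\ZZ(q)[m]=\Sigma^{m,q}\HZ$, $\tM(Y)=\HZ\wedge\Sigma^\infty Y$ and $M(Y)=\tM(Y_+)$.

\item An object is \emph{$c$-connective} if its homotopy groups or homotopy sheaves vanish in degrees $<c$. Simply connected means $2$-connective. We write $\tau_{\ge c}$ for the $c$-connective cover.

\item An $\ell$-equivalence of spaces is a mod $\ell$ homology isomorphism, and $(-)^\wedge$ is $\ell$-completion. We complete only spectra and connected nilpotent spaces. On such spaces completion preserves finite products, fiber sequences and connectivity, and it commutes with $\Omega^\infty$ on $1$-connective spectra \cite{BK}. We put $\hG_wY=(\Gamma_wY)^\wedge$.

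\item $\bF$ denotes an arbitrary prime field, $\mathbb Q$ included.
\end{itemize}

\section{Cellular spaces}\label{sec2}

\subsection{Connectivity and effectivity}

We first state the results from the literature that are used throughout.

\begin{recollection}\label{stable}
Let $f_q$ and $s_q$ be the $q$-effective cover and the $q$-th slice. Both preserve colimits. Let $\SH(c,q)\subset\SH$ be generated under colimits and extensions by the objects $\Sigma^{c+q,q}\Sigma^\infty U_+$ for smooth varieties $U$.
\begin{enumerate}
\item A spectrum lies in $\SH(c,q)$ if and only if it is $c$-connective and $q$-effective. The functors $f_q$, and hence the functors $s_q$, preserve $c$-connective objects \cite[Proposition 4]{Bac}.

\item If $E$ is $c$-connective, then $\map(\Sigma^{w,w}\Sigma^\infty U_+,E)$ is $(c-\dim U)$-connective. So an object that is $c$-connective for all $c$ is zero. If the connectivity of a sequence of objects tends to infinity, then their sum is their product, and any tower formed by them has limit zero.

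\item The zeroth slice of the sphere is $\HZ$ \cite{V04}. Hence $s_qE\simeq s_q(\HZ\wedge E)$ if $E$ is $q$-effective. The functors $f_q$ and $s_q$ lift to $\DM$, and $s_*$ is a lax symmetric monoidal functor to graded objects \cite[\S13.4]{BHo}.

\item $s_0\MGL\simeq\HZ$, the slice $s_q\MGL$ is a finite sum of copies of $\ZZ(q)[2q]$, and $f_q\MGL$ is $q$-connective \cite[\S8]{Hoy}, \cite{Spi}.
\end{enumerate}
\end{recollection}

\begin{recollection}\label{betti}
Let $r$ denote Betti realization of motivic spaces and of motivic spectra. It preserves colimits, finite products of spaces, and smash products. We have $r\MGL\simeq\MU$, and $r\HZ$ is the integral Eilenberg--Mac Lane spectrum. Objects of $\SH(c,q)$ realize to $(c+q)$-connective spectra.

Levine \cite{Lev} proves that $\map(S^{0,0},E)\to rE$ is an equivalence for every effective torsion spectrum $E$. Applied to $\Sigma^{-w,-w}f_wE/\ell$ this gives, for any $E\in\SH$,
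\begin{equation}\label{levine}
\map(\Gm^{\wedge w},E)^\wedge\simeq\Sigma^{-w}(rf_wE)^\wedge.
\end{equation}
\end{recollection}

\begin{recollection}\label{unstable}
A pointed simply connected Nisnevich sheaf $Y$ is $\bA^1$-invariant if and only if its homotopy sheaves are strictly $\bA^1$-invariant. In that case $\pi_i\Gamma_wY=(\pi_iY)_{-w}(\bC)$ is the value on $\bC$ of the $w$-fold contraction \cite{Mor}. In particular, $\Gamma_wY$ is at least as connective as $Y$.

For $c\ge1$ let $O(c,q)\subset\mH_*$ be generated under colimits and cofiber extensions by the spaces $S^{c+q,q}\wedge U_+$. This is the class $O(S^{c+q,q})$ of \cite{ABH}. It shrinks when $c$ or $q$ grows, its objects are $c$-connective, and $\Sigma^\infty$ sends it to $\SH(c,q)$. We use the following results of \cite[Theorem 1 and \S\S3, 4, 6]{ABH}.
\begin{enumerate}
\item If the base and the fiber of a fiber sequence lie in $O(c,q)$, so does the total space.
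\item If $c,q\ge2$, then $\Omega^\infty$ sends $\SH(c,q)$ to $O(c,q)$.
\item If $c,q\ge2$ and $Y\in O(c,q)$, then the fiber of $Y\to QY$ lies in $O(\min(2c-1,c+q-1),2q)$, and so in $O(c+1,q+1)$.
\end{enumerate}
\end{recollection}

\begin{remark}\label{principal}
Let $Y'\to Y\to B$ be a fiber sequence in $\mH_*$ with $B$ connected. Then $G=\Omega B$ acts on $Y'$ with homotopy quotient $Y$, and $B$ is the homotopy quotient of the point. This holds in Nisnevich sheaves and therefore in $\mH$. Since $r$ preserves colimits and finite products, it preserves such fiber sequences. It also preserves connectivity, because a $c$-connective space is a $c$-fold bar construction.
\end{remark}

\subsection{Cellular spaces are projectively generated}

\begin{proposition}\label{sifted}
Sifted colimits of pointed simply connected motivic spaces are computed in Nisnevich sheaves and are preserved by every $\Gamma_w$.
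\end{proposition}

\begin{proof}
Filtered colimits of motivic spaces are computed sectionwise, so only geometric realizations need an argument. Call a simplicial pointed simply connected motivic space $Y_\bullet$ \emph{good} if its realization $|Y_\bullet|$ in sheaves is $\bA^1$-invariant and $|\Gamma_wY_\bullet|\to\Gamma_w|Y_\bullet|$ is an equivalence for all $w$.

Suppose first that $Y_\bullet=K(A_\bullet,n)$ for strictly $\bA^1$-invariant sheaves $A_\bullet$. Colimits of Nisnevich sheaves of spectra are computed sectionwise. So they preserve $\bA^1$-invariance and commute with $\map(\Gm^{\wedge w},-)$. The sheaves $A_j[n]$ and the spectra $\map(\Gm^{\wedge w},A_j[n])$ are connective, and $\Omega^\infty$ preserves realizations of connective objects. Hence $Y_\bullet$ is good.

Realization preserves fiber sequences with levelwise connected base, both in spaces and in sheaves. By induction along the principal Postnikov tower, all truncations $\tau_{\le n}Y_\bullet$ of an arbitrary $Y_\bullet$ are therefore good. Finally, $Y_\bullet\to\tau_{\le n}Y_\bullet$ induces isomorphisms on $\pi_i$ for $i\le n$ after applying realization or $\Gamma_w$. So the homotopy sheaves of $|Y_\bullet|$ are strictly $\bA^1$-invariant, and $Y_\bullet$ is good.
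\end{proof}

\begin{notation}
Let $\mV\subset\mH^\cell$ be the full subcategory of finite wedges of spheres $S^{w+2,w}$ with $w\ge2$. We write $\Fun^\times$ for functors that preserve finite products.
\end{notation}

\begin{corollary}\label{proj}
The restricted Yoneda functor $\mH^\cell\to\Fun^\times(\mV^\op,\mS)$ is an equivalence.
\end{corollary}

\begin{proof}
The objects of $\mH^\cell$ lie in $O(2,2)$ and so are simply connected. The functor $\Omega^2$ preserves sifted colimits of simply connected spaces. By Proposition \ref{sifted} the functor $\Map_*(S^{w+2,w},-)=\Omega^2\Gamma_w$ therefore preserves sifted colimits in $\mH^\cell$. So the left adjoint of the restricted Yoneda functor is fully faithful \cite[Proposition 5.5.8.22]{HTT}. Its image is closed under colimits and contains the generating spheres, which are suspensions of objects of $\mV$.
\end{proof}

\subsection{Tate spaces}

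The functor $C\mapsto C\otimes\ZZ(q)[2q]$ from the derived $\infty$-category of abelian groups to $\DM$ is fully faithful and preserves colimits.

\begin{definition}
An effective motive $N$ \emph{has Tate slices} if for every $q$ there is a complex $C_q(N)$ with $s_qN\simeq C_q(N)\otimes\ZZ(q)[2q]$. We write $N\le a$ if in addition every $C_q(N)$ is perfect and $H_i(C_q(N)\otimes\bF)=0$ for all $i>a$ and all $\bF$. Equivalently, every $C_q(N)$ is represented by a finite complex of finite free abelian groups in degrees $\le a$.

A pointed motivic space $Y$ is a \emph{Tate space} if $\tM(Y)$ is $1$-effective and has Tate slices. We put $C_q(Y)=C_q(M(Y))$, so that $C_0(Y)=\ZZ$. We write $Y\le a$ if $Y$ is a Tate space and $\tM(Y)\le a$. A Tate space is \emph{even} if every $C_q(Y)$ is a finite free abelian group in degree $0$.
\end{definition}

For example, $S^{m,w}\le m-2w$ if $w\ge1$.

\begin{remark}\label{kunneth}
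If $N'$ has Tate slices, then $s_*N\otimes s_*N'\to s_*(N\otimes N')$ is an equivalence for every effective motive $N$. Indeed, in weight $q$ both sides preserve colimits in $N'$ and vanish if $N'$ is $(q+1)$-effective. This leaves the case $N'=\ZZ(j)$, which is clear. In particular, $N\le a$ and $N'\le a'$ imply $N\otimes N'\le a+a'$.
\end{remark}

\begin{remark}\label{homology}
If $Y$ is a Tate space, then the singular chain complex of $rY$ is filtered by the complexes $rf_qM(Y)$. These are $q$-connective by Recollections \ref{stable} and \ref{betti}, and the layers are $C_q(Y)[2q]$. So if each $C_q(Y)$ has homology only in degrees $0$ and $-1$, then $H_{2q+i}(rY)\cong H_i(C_q(Y))$ for $i=0,-1$.
\end{remark}

\begin{lemma}\label{total}
Let $Y'\to Y\to B$ be a fiber sequence with $B$ connected. If $Y$ and $G=\Omega B$ are Tate spaces, so is $Y'$. The fiber of $C_q(Y')\to C_q(Y)$ has a finite filtration with layers $C_i(Y)\otimes C_j(G)$ for $i+j=q$ and $j\ge1$.
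\end{lemma}

\begin{proof}
We have $M(Y)\simeq M(Y')\otimes_{M(G)}\ZZ$. By the skeletal filtration of the bar construction, the cofiber of $s_qM(Y')\to s_qM(Y)$ has a finite filtration with layers $s_q(M(Y')\otimes(\Sigma\tM(G))^{\otimes n})$ for $1\le n\le q$. By Remark \ref{kunneth} these involve only the slices of $M(Y')$ of weight $<q$. Induction on $q$ shows that $Y'$ is a Tate space.

Now $A=C_*(G)$ is a graded $\bE_1$-algebra with $A_0=\ZZ$, and $C_*(Y)\simeq C_*(Y')\otimes_A\ZZ$. Filter $A$ by the left submodules $A_{\ge j}$. The $j$-th layer is concentrated in one weight, so $A$ acts on it through $A_0$. Hence $C_*(Y')=C_*(Y')\otimes_AA$ has a filtration, finite in each weight, with layers $C_*(Y)\otimes A_j$.
\end{proof}

\begin{lemma}\label{loops}
Let $B$ be simply connected and $B\le a$ for some $a\le0$. Then $\Omega B\le a-1$.
\end{lemma}

\begin{proof}
The motive $N=\Sigma\tM(\Omega B)$ is $2$-connective. The motive $\tM(B)$ has an exhaustive increasing filtration with layers $N^{\otimes n}$ for $n\ge1$. Since $s_0\tM(B)=0$, the motive $\Sigma s_0N$ has such a filtration with layers $s_0(N^{\otimes n})\simeq s_0((s_0N)^{\otimes n})$ for $n\ge2$. So if $s_0N$ is $c$-connective, then it is $(2c-1)$-connective. Starting from $c=2$ we get $s_0N=0$.

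Suppose that $N/f_qN\le a$. For $n\ge2$ we have $s_q(N^{\otimes n})\simeq s_q((N/f_qN)^{\otimes n})\le na\le a$, and this slice vanishes for $n>q$. Thus $s_qN$ is the fiber of a map between two motives that are $\le a$, and so $s_qN\le a$. By induction $N\le a$.
\end{proof}

\begin{lemma}\label{lowest}
Let $Y\to B$ be a pointed map with fiber $\Phi$ and cofiber $K$. Assume that $B$ is simply connected, $B\le0$, and $\Sigma^\infty\Phi$ is $q$-effective. Then the cofiber of $\Sigma^\infty\Sigma\Phi\to\Sigma^\infty K$ is $(q+1)$-effective.
\end{lemma}

\begin{proof}
Let $G=\Omega B$. The spectrum $\Sigma^\infty G$ is $1$-effective by Lemma \ref{loops} and Recollection \ref{stable}(3). By Remark \ref{principal}, $\Sigma^\infty K$ is the homotopy quotient by $G$ of the cofiber of $\Sigma^\infty\Phi_+\to S^{0,0}$, and this cofiber is $\Sigma^\infty\Sigma\Phi$. The higher layers of the skeletal filtration are $\Sigma^\infty(\Sigma\Phi\wedge(\Sigma G)^{\wedge n})$ for $n\ge1$. They are $(q+1)$-effective.
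\end{proof}

For a pointed map $Y\to B$ let $Y\times B^\bullet$ be the cosimplicial cobar construction. Its totalization is the fiber of the map.

\begin{lemma}\label{EM}
Let $Y'\to Y\to B$ be a fiber sequence with $B$ simply connected and $Y,B\le0$. Let $N_n$ be the fiber of $\Sigma^\infty Y'\to\Tot_n\Sigma^\infty(Y\times B^\bullet)$. Then $\HZ\wedge N_n\le-n-1$.
\end{lemma}

\begin{proof}
For $n\ge1$ there are fiber sequences
$$N_n\to N_{n-1}\to\Sigma^{-n}\Sigma^\infty(Y_+\wedge B^{\wedge n}).$$
For a fiber sequence of ordinary spaces with simply connected base, the analogue of the last term is $n$-connective and the Eilenberg--Moore tower converges \cite{Dwy}. So the analogue of $N_n$ is $(n+1)$-connective. We apply this on Nisnevich stalks. The functor from sheaves of spectra to $\SH$ is exact and preserves connectivity, so $N_n$ is $(n+1)$-connective.

The motive of the last term is $n$-effective and $\le-n$. Hence $s_q(\HZ\wedge N_n)$ is independent of $n$ for $n\ge q$. This common value is arbitrarily connective, so it is zero. The claim follows in each weight by descending induction on $n$.
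\end{proof}

\section{A model for admissible spaces}\label{sec3}

In this section we describe the maps into the following spaces (Theorem \ref{resolve}).

\begin{definition}
A pointed motivic space $Y$ is \emph{admissible} if $Y\in O(2,2)$ and $Y\le0$.
\end{definition}

\begin{example}\label{examples}
Finite wedges of spheres $S^{a,b}$ with $b+2\le a\le2b$ are admissible. This includes all objects of $\mV$.

The space $BSL_n$ is admissible and even. Its motive is a sum of motives $\ZZ(q)[2q]$ indexed by the monomials in $c_2,\dots,c_n$. The fiber sequences $SL_{j-1}\to SL_j\to\bA^j\setminus0$ give $SL_n\in O(1,2)$, and the skeletal filtration then gives $BSL_n\in O(2,2)$.
\end{example}

\subsection{Motivic Wilson spaces are topological}

\begin{notation}
A \emph{free module} is an $\MGL$-module of the form $F=\bigoplus_{n\ge2}A_n\otimes\Sigma^{2n,n}\MGL$, where the $A_n$ are finite free abelian groups. We put $W_F=\Omega^\infty F$.
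\end{notation}

By Recollection \ref{stable}, the cover $f_qF$ is $q$-connective, the quotient $F/f_qF$ is a finite extension of motives $\ZZ(j)[2j]$ with $j<q$, and $F\simeq\lim_qF/f_qF$. It follows that
\begin{equation}\label{cover}
rf_qF\simeq\tau_{\ge2q}rF.
\end{equation}
The next theorem is the form of the Wilson space hypothesis that we need. It is proved in the appendix.

\begin{theorem}\label{wilson}
For every free module $F$ the space $W_F$ is even, and the natural map $rW_F\to\Omega^\infty rF$ is an equivalence.
\end{theorem}

\begin{lemma}\label{top}
Let $N$ be an effective spectrum with $\HZ\wedge N\le a$. Write $C_j=C_j(\HZ\wedge N)$.
\begin{enumerate}
\item For every free module $F$ and every $j$, the spectra $\map(N,f_jF)$ and $\map(N,F^\wedge)$ are $(-a)$-connective.
\item Assume that $N$ is $q$-effective with $q\ge2$, and that $C_q$ is $a$-connective. Then there are a $q$-effective free module $F$ and a map $u:N\to\Sigma^aF$ with two properties. The map $s_qu$ is an equivalence. The induced map $\HZ\wedge N\to\Sigma^a\HZ\wedge_\MGL F$ is injective on $H_a(C_j(-)\otimes\bF)$ for all $j$ and $\bF$.
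\end{enumerate}
\end{lemma}

\begin{proof}
1. The functor $\map_\DM(-,\ZZ(i)[2i])$ vanishes on $(i+1)$-effective motives. Its values on the motives $\ZZ(j)[2j]$ are connective. So its value on a motive that is $\le a$ is $(-a)$-connective. Thus $\map(N,f_jF)$ is the limit of a tower with $(-a)$-connective layers. The transition maps are surjective on $\pi_{-a}$, so the limit is $(-a)$-connective. Completion preserves connectivity.

2. Represent $C_j$ by a finite complex of finite free groups in degrees $\le a$, and let $A_j$ be its term in degree $a$. We can take the zero complex for $j<q$ and a complex concentrated in degree $a$ for $j=q$. The projection $C_j\to A_j[a]$ is injective on $H_a(-\otimes\bF)$.

Put $N'=\HZ\wedge N$. The projection is a map $s_jN'\to A_j\otimes\ZZ(j)[2j+a]$. It extends over $N'/f_{j+1}N'$, because the obstruction lies in $\pi_{-a-1}\map_\DM(N'/f_jN',A_j\otimes\ZZ(j)[2j])=0$. The resulting map from $N$ lifts to $A_j\otimes\Sigma^{2j+a,j}\MGL$, because the obstruction lies in $\pi_{-a-1}\map(N,A_j\otimes f_{j+1}\Sigma^{2j,j}\MGL)=0$. The product of these targets over $j$ is their sum, and the lifts together define $u$.
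\end{proof}

\begin{lemma}\label{compare}
Let $X$ be even and $F$ a free module. Then realization
$$\map(\Sigma^\infty X,F)^\wedge\to\map(\Sigma^\infty rX,rF)^\wedge$$
is an isomorphism on $\pi_i$ for $i\ge0$.
\end{lemma}

\begin{proof}
We show that the fiber has homotopy only in degrees $\le-3$. This property is closed under extensions and limits, and both sides are the limits of their values on the quotients $F/f_qF$. So we may replace $F$ by $\ZZ(q)[2q]$.

The fiber is then the value at $\tM(X)$ of an exact functor on $\DM$. For $j\le q$ its value at $\ZZ(j)[2j]$ is zero by (\ref{levine}). For $j>q$ it is $\ZZ_\ell$ in degree $2q-2j-1\le-3$. For $j\ge2q+2$ its value at $f_j\tM(X)$ lies in degrees $\le-3$, because the motivic side vanishes and $rf_j\tM(X)$ is $j$-connective. The motive $\tM(X)$ is a finite extension of these objects.
\end{proof}

\begin{construction}\label{hat}
For a free module $F$ put $\hW_F=\Omega^\infty\tau_{\ge2}(F^\wedge)$. If $X$ is simply connected, then
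\begin{equation}\label{maps}
\Map_*(X,\hW_F)\simeq\Omega^\infty\map(\Sigma^\infty X,F)^\wedge.
\end{equation}
The same formula holds for $X=\Gm^{\wedge w}$, because $\map(\Gm^{\wedge w},-)$ is $t$-exact and $\map(\Gm^{\wedge w},F)^\wedge$ is $2$-connective.

The prime $\ell$ acts invertibly on the cofiber of $F\to F^\wedge$. Since $F$ is $2$-connective, this cofiber has the same truncation $\tau_{\le1}$ as $F^\wedge$. So $F\to\tau_{\ge2}(F^\wedge)$ is an equivalence mod $\ell$. Hence $W_F\to\hW_F$ is an $\ell$-equivalence on all stalks, and $\Sigma^\infty W_F\to\Sigma^\infty\hW_F$ is an equivalence mod $\ell$. Theorem \ref{wilson} now gives
$$(r\hW_F)^\wedge\simeq(rW_F)^\wedge\simeq\Omega^\infty(rF)^\wedge.$$
These spaces are exactly the objects of $\mW$.
\end{construction}

\begin{proposition}\label{nu}
The functor $X\mapsto(rX)^\wedge$ is an equivalence from the full subcategory of $\mH_*$ spanned by the spaces $\hW_F$ to $\mW$. Let $\nu$ be its inverse, and for $X\in\mH_*$ put
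$$h_X:=\Map_*(X,\nu(-)):\mW\to\mS.$$
\begin{enumerate}
\item If $X$ is even and simply connected, then $h_X\simeq\Map_*(rX,-)$.
\item For $m\ge w\ge0$ we have $h_{S^{m,w}}\simeq\Omega^m\tau_{\ge2w}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Under (\ref{maps}), the map $\Map_*(X,\hW_F)\to\Map_*(rX,(r\hW_F)^\wedge)$ is $\Omega^\infty$ of the stable realization map. By Lemma \ref{compare} it is an equivalence if $X$ is even and simply connected, for instance if $X=W_{F'}$. Both sides invert the map $W_{F'}\to\hW_{F'}$. This proves the first assertion and 1.

For 2 it suffices to treat $X=\Gm^{\wedge w}$. Realization is a natural transformation $h_X\to\Omega^w$ of functors on $\mW$. By (\ref{levine}), (\ref{cover}) and (\ref{maps}), each of its components is a $w$-connective cover. So it lifts uniquely to a natural equivalence from $h_X$ to $\tau_{\ge w}\Omega^w=\Omega^w\tau_{\ge2w}$.
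\end{proof}

\subsection{Resolutions by Wilson spaces}

\begin{proposition}\label{tower}
Let $Y$ be admissible. There is a tower $\dots\to Y_2\to Y_1\to Y_0=*$ under $Y$ with the following properties, where $\Phi_s$ and $K_s$ are the fiber and the cofiber of $Y\to Y_s$.
\begin{enumerate}
\item $Y_s$ is simply connected and $Y_s\le0$.
\item $K_s\le1-s$.
\item $\Phi_s\in O(2,s+2)$.
\item $Y_{s+1}$ is the fiber of a map $Y_s\to\Omega^\infty\Sigma^{1-s}F_s$ for an $(s+2)$-effective free module $F_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Properties 1--3 hold for $s=0$. Assume them for $s$ and put $q=s+2$.

By Lemma \ref{lowest} the spectrum $\Sigma^\infty K_s$ is $q$-effective, and
\begin{equation}\label{bottom}
s_q\Sigma^\infty\Sigma\Phi_s\simeq s_q\Sigma^\infty K_s\simeq C_q(K_s)\otimes\ZZ(q)[2q].
\end{equation}
The left side is $3$-connective. Applying $\map(\Gm^{\wedge q},-)$ shows that $C_q(K_s)[q]$ is $3$-connective, so $C_q(K_s)$ is $(1-s)$-connective. Lemma \ref{top} with $a=1-s$ gives a $q$-effective free module $F_s$ and a map $u:\Sigma^\infty K_s\to\Sigma^{1-s}F_s$. Let $Y_{s+1}$ be the fiber of
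$$Y_s\to K_s\to\Omega^\infty\Sigma^{1-s}F_s.$$
The canonical null homotopy of $Y\to K_s$ lifts the map from $Y$ to $Y_{s+1}$. We check properties 1--3 for $s+1$.

\emph{Property 1.} The fiber of $Y_{s+1}\to Y_s$ is $G=\Omega^sW_{F_s}$. Since $W_{F_s}$ is $(s+2)$-connective, $G$ is simply connected, and hence so is $Y_{s+1}$. Theorem \ref{wilson} and Lemma \ref{loops} give $G\le-s$. By Lemma \ref{total} we have $Y_{s+1}\le0$.

\emph{Property 2.} Let $D$ be the cofiber of $Y_{s+1}\to Y_s$. Lemma \ref{total} also gives $D\le1-s$. There is a cofiber sequence $K_{s+1}\to K_s\to D$, and $u$ factors through $\Sigma^\infty D$. So $K_s\to D$ is injective on $H_{1-s}(C_j(-)\otimes\bF)$ for all $j\ge1$. The long exact sequence yields $K_{s+1}\le-s$.

\emph{Property 3.} The space $\Phi_{s+1}$ is the fiber of the map $\Phi_s\to G$ adjoint to
$$v:\Sigma^\infty\Phi_s\to\Sigma^{-1}\Sigma^\infty K_s\to\Sigma^{-s}F_s.$$
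This is a map of $q$-effective spectra. It is an equivalence on $s_q$ by (\ref{bottom}) and the choice of $u$. Hence $\fib(v)\simeq\fib(f_{q+1}v)$. The source of $f_{q+1}v$ is $2$-connective. Its target is $3$-connective, since $q+1-s=3$. Therefore $\fib(v)\in\SH(2,q+1)$. Factoring $\Phi_s\to G$ through $Q\Phi_s$ gives a fiber sequence
$$\fib(\Phi_s\to Q\Phi_s)\to\Phi_{s+1}\to\Omega^\infty\fib(v).$$
By Recollection \ref{unstable} both ends lie in $O(2,q+1)$, and hence so does $\Phi_{s+1}$.
\end{proof}

The connectivity of $\Phi_s$ need not grow with $s$. The next lemma shows that the tower nevertheless converges $\ell$-adically.

\begin{lemma}\label{converge}
Let $\Phi\in O(2,q)$ with $q\ge2$.
\begin{enumerate}
\item If $0\le w\le q$, then $\hG_w\Phi$ is $(q-w)$-connective.
\item If $k$ is a finitely generated field over $\bC$ of transcendence degree $d\le q$, then $\Phi(k)^\wedge$ is $(q-2d)$-connective.
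\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Phi^0=\Phi$ and $\Phi^{j+1}=\fib(\Phi^j\to Q\Phi^j)$. By Recollection \ref{unstable} we have $\Phi^j\in O(j+2,q)$, so the claims hold for $\Phi^j$ if $j$ is large. Both functors preserve fiber sequences of simply connected spaces. It is therefore enough to treat $\Omega^\infty E$ for $E\in\SH(2,q)$. In this case $rE$ is $q$-connective, and 1 follows from (\ref{levine}).

For 2 let $U$ be a smooth affine variety with function field $k$. Choose a smooth projective compactification with a strict normal crossings boundary. By purity, $\Sigma^\infty U_+$ is a finite extension of shifts of Thom spectra of bundles $V$ on smooth projective varieties $Z$ with $\operatorname{rank}V+\dim Z=d$. The dual of such a Thom spectrum is the Thom spectrum of $-V-T_Z$, which is $(-d)$-effective. So $\Sigma^\infty U_+$ is dualizable, and the smash product of its dual with $E$ is effective. Recollection \ref{betti} gives
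$$\map(\Sigma^\infty U_+,E)/\ell\simeq\map(\Sigma^\infty U(\bC)_+,rE)/\ell.$$
The right side is $(q-2d)$-connective. Now pass to the colimit over $U$.
\end{proof}

\begin{notation}\label{P}
Let $\mP_0$ be the class of spaces $W_F$. Let $\mP_{n+1}$ be the class of fibers of pointed maps $Y\to B$, where $Y,B\in\mP_n$ and $B$ is $3$-connective.
\end{notation}

Each $\mP_n$ is closed under finite products and contained in $\mP_{n+1}$. Its objects are simply connected, and they are $\le0$ by Lemmas \ref{total} and \ref{loops}. Every stage $Y_s$ of the tower lies in some $\mP_n$. Indeed, $Y_1=W_{F_0}$, and for $s\ge1$ the space $\Omega^\infty\Sigma^{1-s}F_s=\Omega^{s-1}W_{F_s}$ is $3$-connective and lies in $\mP_{s-1}$.

By Proposition \ref{nu}, the functor $X\mapsto h_X$ gives a natural map
$$\Gamma_wY\to T_wY:=\Nat(h_Y,\Omega^w\tau_{\ge2w}).$$

\begin{theorem}\label{resolve}
If $Y$ is admissible and $w\ge0$, then $\Gamma_wY\to T_wY$ exhibits $T_wY$ as the $\ell$-completion of $\Gamma_wY$.
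\end{theorem}

\begin{proof}
We first prove the assertion for the objects of $\mP_n$, by induction on $n$. The functor $h_{W_F}\simeq h_{\hW_F}$ is corepresentable on $\mW$. By the Yoneda lemma $T_wW_F\simeq\Gamma_w\hW_F$. By (\ref{maps}) this is the completion of $\Gamma_wW_F$.

Let $Y'$ be the fiber of $Y\to B$, where $Y,B\in\mP_n$ and $B$ is $3$-connective. Let $F$ be a free module. In the notation of Lemma \ref{EM}, the spectrum $\map(N_j,F^\wedge)$ is $(j+1)$-connective by Lemma \ref{top}. Letting $j$ go to infinity we obtain
$$|\map(\Sigma^\infty(Y\times B^\bullet),F^\wedge)|\simeq\map(\Sigma^\infty Y',F^\wedge).$$
All spectra in this formula are connective, again by Lemma \ref{top}. So $\Omega^\infty$ preserves the realization, and $|h_{Y\times B^\bullet}|\to h_{Y'}$ is an equivalence of functors on $\mW$. Hence $T_wY'\simeq\Tot T_w(Y\times B^\bullet)$. All terms $Y\times B^j$ lie in $\mP_n$, so induction gives
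$$T_wY'\simeq\Tot\big(\hG_wY\times(\hG_wB)^\bullet\big)\simeq\fib(\hG_wY\to\hG_wB)\simeq\hG_wY'.$$

Now let $Y$ be admissible and take the tower of Proposition \ref{tower}. By property 2 and Lemma \ref{top}, the spectrum $\map(\Sigma^\infty K_s,F^\wedge)$ is $(s-1)$-connective. So $\colim_sh_{Y_s}\simeq h_Y$, and
$$T_wY\simeq\lim_sT_wY_s\simeq\lim_s\hG_wY_s.$$
The fiber of $\hG_wY\to\hG_wY_s$ is $\hG_w\Phi_s$. By property 3 and Lemma \ref{converge} its connectivity tends to infinity. So the limit is $\hG_wY$.
\end{proof}

\section{A model for cellular motivic spaces}\label{sec4}

We now apply Theorem \ref{resolve} to the objects of $\mV$.

\begin{definition}
Let $\Theta\subset\Fun(\mW,\mS)$ be the full subcategory of finite products of the functors $\Omega^{w+2}\tau_{\ge2w}$ for $w\ge2$, and let $\Alg_\Theta=\Fun^\times(\Theta,\mS)$.

The functor $\Omega^2(\Omega^w\tau_{\ge2w})$ is a grouplike $\bE_2$-object of $\Theta$. So its image under $A\in\Alg_\Theta$ is the double loop space of a unique pointed simply connected space $A_w$. A map $A\to A'$ is an \emph{$\ell$-equivalence} if $A_w\to A'_w$ is one for every $w\ge2$.
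\end{definition}

\begin{theorem}\label{main}
There is an adjunction
$$h_!:\mH^\cell\rightleftarrows\Alg_\Theta:h^*$$
with natural equivalences $\Gamma_wh^*A\simeq A_w$ for $w\ge2$. Both functors preserve $\ell$-equivalences, and the unit and the counit are $\ell$-equivalences. Hence the adjunction induces an equivalence between the localizations at the $\ell$-equivalences.
\end{theorem}

\begin{proof}
By Proposition \ref{nu}, the rule $X\mapsto h_X$ is a functor $h:\mV^\op\to\Theta$. It preserves finite products. It sends the $\bE_2$-object $\Sigma^2\Gm^{\wedge w}$ of $\mV^\op$ to the $\bE_2$-object $\Omega^2(\Omega^w\tau_{\ge2w})$.

Identify $\mH^\cell$ with $\Fun^\times(\mV^\op,\mS)$ by Corollary \ref{proj}, and let $h^*$ be restriction along $h$. Then $\Gamma_wh^*A\simeq A_w$. So $h^*$ preserves and reflects $\ell$-equivalences. It also preserves limits and sifted colimits, which are computed objectwise on both sides. Its left adjoint $h_!$ sends $Y\in\mV$ to the functor $\Nat(h_Y,-)$.

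Let $Y\in\mV$. The value of the unit $Y\to h^*h_!Y$ on $S^{w+2,w}$ is the map of double loop spaces $\Omega^2\Gamma_wY\to\Omega^2T_wY$. Since $Y$ is admissible, Theorem \ref{resolve} shows that the unit is an $\ell$-equivalence.

The functors $\Gamma_w$ and $\Gamma_wh^*h_!$ preserve sifted colimits, and $\ell$-equivalences of spaces are closed under colimits. As $\mV$ generates $\mH^\cell$ under sifted colimits, the unit is an $\ell$-equivalence at every object. It follows that $h_!$ preserves $\ell$-equivalences. By the triangle identity $h^*$ sends the counit to an $\ell$-equivalence, so the counit is one.
\end{proof}

Next we make the homotopy groups explicit. Recall the monad $R=\Omega^\infty(\MU\wedge-)$ on pointed spaces.

\begin{corollary}\label{groups}
Let $w\ge0$.
\begin{enumerate}
\item If $b+2\le a\le2b$, then $\hG_wS^{a,b}\simeq\Nat(\Omega^a\tau_{\ge2b},\Omega^w\tau_{\ge2w})$.
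\item If $Y$ is admissible and even, then $\hG_wY\simeq\Omega^w\Tot\tau_{\ge2w}(R^{\bullet+1}rY)^\wedge$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim is Theorem \ref{resolve} together with Proposition \ref{nu}.

For the second put $K=rY$, so that $h_Y\simeq\Map_*(K,-)$. The space $K$ is $4$-connective. By Remark \ref{homology} its homology is free, of finite type and even. So $\MU\wedge K\simeq rF$ for a free module $F$, and $RK\simeq rW_F$ has the same properties as $K$. By induction all spaces $(R^{n+1}K)^\wedge$ lie in $\mW$.

Every $W\in\mW$ is $\Omega^\infty$ of an $\MU$-module and so admits the structure of an $R$-algebra. This structure splits the augmented simplicial space $\Map_*(R^{\bullet+1}K,W)\to\Map_*(K,W)$. Hence $h_Y$ is the realization of the functors corepresented by $(R^{\bullet+1}K)^\wedge$. Now apply Theorem \ref{resolve} and the Yoneda lemma.
\end{proof}

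\begin{remark}
The spectral sequence of the cosimplicial space $\tau_{\ge2w}(R^{\bullet+1}rY)^\wedge$ maps to the $\ell$-adic unstable Adams--Novikov spectral sequence of $rY$. On $E_2^{s,t}$ this map is an isomorphism for $t\ge2w$, and its source vanishes for $t<2w$. So the weight cuts off the classical spectral sequence, as it does for spectra.
\end{remark}

\begin{corollary}\label{range}
If $Y$ is admissible or cellular and $0\le w\le2$, then $\hG_wY\simeq\Omega^w(rY)^\wedge$. If $Y$ is admissible, $w\ge3$ and $m\ge2w-1$, then $\widehat\pi_{m,w}Y\to\pi_m(rY)^\wedge$ is an isomorphism.
\end{corollary}

\begin{proof}
Consider the realization map $\hG_wY\to\Omega^w(rY)^\wedge$. For $Y=W_F$ it is $\Omega^w\tau_{\ge2w}W\to\Omega^wW$ for a Wilson space $W$. This is an equivalence for $w\le2$. For $w\ge3$ its fiber is $(w-3)$-truncated, since $W$ has only even homotopy groups.

Both properties pass to fibers, so they hold on every $\mP_n$ by Remark \ref{principal}. They also pass to limits of towers. So they hold for admissible $Y$, because the connectivities of $\hG_w\Phi_s$ and $r\Phi_s$ tend to infinity.

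Finally let $w\le2$. Cellular spaces have $4$-connective realizations, so $\Omega^wr$ preserves sifted colimits on $\mH^\cell$. Hence $\Gamma_wY\to\Omega^wrY$ is an $\ell$-equivalence for all cellular $Y$, since it is one on $\mV$.
\end{proof}

We finish with the values on function fields.

\begin{construction}
Let $k$ be a finitely generated field over $\bC$ of transcendence degree $d$. Choose a totally ordered set $\mB$ of tuples $\beta=(a_1,\dots,a_{|\beta|})$ in $k^\times$ whose symbols form a basis of $K^M_*(k)/\ell$. By the norm residue theorem \cite{V11} we have $|\beta|\le d$, and $\mB$ is a basis of $H^{*,*}(k;\ZZ/\ell)$ over $H^{*,*}(\bC;\ZZ/\ell)$.

Each $\beta$ is a $k$-point of $\Gm^{\wedge|\beta|}$ and so gives a natural map $\Gamma_{|\beta|}Y\to Y(k)$. Multiplying loops in the order of $\mB$ defines a natural map
$$\sigma_Y:\colim_{J\subset\mB\text{ finite}}\ \prod_{\beta\in J}\Omega\Gamma_{|\beta|}Y\longrightarrow\Omega Y(k).$$
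\end{construction}

\begin{theorem}\label{fields}
If $Y$ is admissible or cellular, then $\sigma_Y$ is an $\ell$-equivalence.
\end{theorem}

\begin{proof}
For simply connected $Y$ the source and the target of $\sigma_Y$ are connected nilpotent spaces. As functors of $Y$ they preserve fiber sequences of simply connected spaces. By Proposition \ref{sifted} they also preserve sifted colimits.

For $Y=\Omega^\infty E$ the map $\sigma_Y$ is $\Omega^{\infty+1}$ of the map
$$\bigoplus_{\beta\in\mB}\map(\Gm^{\wedge|\beta|},E)\to E(k).$$
For $E=\ZZ(q)[2q]$ this is an equivalence mod $\ell$ by the choice of $\mB$. So it is one for $E=F/f_qF$, where $F$ is a free module. Since $f_qF$ is $q$-connective, it is one for $E=F$. The theorem thus holds on $\mP_0$, and hence on every $\mP_n$.

Let $Y$ be admissible. By Lemma \ref{converge} and the bound $|\beta|\le d$, the connectivities of the completed source and target of $\sigma_{\Phi_s}$ tend to infinity with $s$. So the theorem for the spaces $Y_s$ implies it for $Y$. In particular it holds on $\mV$, and therefore on $\mH^\cell$.
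\end{proof}

\begin{corollary}\label{leq}
A map $Y\to Y'$ in $\mH^\cell$ is an $\ell$-equivalence if and only if $Y(k)\to Y'(k)$ is an $\ell$-equivalence for every finitely generated field $k$ over $\bC$.
\end{corollary}

\begin{proof}
The spaces $rY$ and $rY'$ are $4$-connective. So by Corollary \ref{range} an $\ell$-equivalence on $\Gamma_2$ is also one on $\Gamma_0$ and $\Gamma_1$. Theorem \ref{fields} now gives one implication. For the other take $k=\bC(t_1,\dots,t_w)$. Then $\mB$ contains a symbol of length $w$, so $\Omega\Gamma_wY$ is a natural retract of the source of $\sigma_Y$.
\end{proof}

\appendix

\section{Appendix}

Here we prove Theorem \ref{wilson}, using only Section \ref{sec2}. Fix $n\ge1$, and put $E=\Sigma^{2n,n}\MGL$ and $W_n=\Omega^\infty E$. The slice tower bounds the complexes $C_q(W_n)$ from below (Lemma \ref{below}). A smooth model bounds them from above (Lemma \ref{smooth}).

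\begin{recollection}\label{voe}
Let $q\ge1$ and $K=\Omega^\infty\ZZ(q)[2q]$. By Voevodsky \cite[\S3]{V10}, the motive $\tM(K)\otimes\bF$ is a sum of motives $\bF(j)[i]$ with $j\ge q$ and $i\ge2j$, and $rK\simeq K(\ZZ,2q)$.

It follows that $K$ is a Tate space. Indeed, put $C=\map_\DM(\ZZ(j)[2j],s_j\tM(K))$. The cofiber of $C\otimes\ZZ(j)[2j]\to s_j\tM(K)$ vanishes after tensoring with every $\bF$, so it is zero. In the same way $C=0$ for $j<q$.

The natural map $rK\to\Omega^\infty r(\ZZ(q)[2q])$ is surjective on $\pi_{2q}=\ZZ$, since the unit $S^{2q,q}\to K$ maps to a generator. So it is an equivalence.
\end{recollection}

\begin{lemma}\label{below}
The space $W_n$ is a Tate space with $C_q(W_n)=0$ for $0<q<n$, and all complexes $C_q(W_n)\otimes\bF$ are connective. The map $rW_n\to\Omega^\infty\Sigma^{2n}\MU$ is an equivalence.
\end{lemma}

\begin{proof}
Put $P_q=\Omega^\infty(E/f_{q+1}E)$, so that $P_{n-1}=*$. There are fiber sequences
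$$P_q\to P_{q-1}\to\Omega^\infty\Sigma s_qE.$$
The base is connected, and its loop space is a finite product of copies of $\Omega^\infty\ZZ(q)[2q]$. By Lemma \ref{total} and Recollection \ref{voe}, each $P_q$ has the properties in the first sentence of the lemma, and $s_jM(P_q)$ is independent of $q$ for $q\ge j$.

The fiber of $W_n\to P_q$ is $(q+1)$-connective. By Recollection \ref{stable}(1), so is the fiber of $s_jM(W_n)\to s_jM(P_q)$. The latter fiber is independent of $q$ for $q\ge j$, so it is zero. This proves the first assertion.

By Remark \ref{principal} and induction on $q$, the maps $rP_q\to\Omega^\infty r(E/f_{q+1}E)$ are equivalences. The second assertion follows since $r$ preserves connectivity.
\end{proof}

The next lemma adapts the Hilbert scheme models for $\Omega^\infty\MGL$ from \cite{EHKSY} and \cite{BEHKSY}.

\begin{lemma}\label{smooth}
The motive $M(W_n)$ lies in the closure of the motives of smooth varieties under filtered colimits and retracts.
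\end{lemma}

\begin{proof}
By the projective bundle formula $W_n$ is a retract of $\Omega^\infty(\MGL\wedge\bP^n_+)$. Let $\mM(U)$ be the groupoid of finite syntomic $U$-schemes $Z$ with a map $Z\to\bP^n$. Disjoint union makes $\mM$ a presheaf of commutative monoids. Very effective $\MGL$-modules are equivalent to grouplike motivic spaces with finite syntomic transfers \cite[\S4.1]{EHKSY}. Under this equivalence, $\Omega^\infty(\MGL\wedge\bP^n_+)$ is the group completion $\mM^{\mathrm{gp}}$ of $\mM$ in $\mH$. Fix a point $0\in\bP^n(\bC)$ and let $e\in\mM(\bC)$ be the corresponding section of degree one.

\emph{Step 1: a monoid map from $\mM$ to a commutative monoid in $\mH$ that inverts $e$ inverts every section.} Invertibility is a local condition. So consider a section $Z\to\bP^n$ over a local ring $A$ of a smooth variety. Some hyperplane defined over $\bC$ misses $0$ and the images of the finitely many closed points of $Z$. Then $Z$ maps to its complement $\bA^n$. After an $\bA^1$-homotopy we may assume that the map is constant with value $0$.

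Write $Z=\operatorname{Spec}A[x_1,\dots,x_N]/I$. The conormal module $I/I^2$ is free of rank $N$, because $Z$ is semilocal and syntomic of relative dimension $0$. Choose $p_1,\dots,p_N\in I$ that give a basis. Each $x_i$ satisfies a monic equation on $Z$. By adding a high power of this equation to $p_i$, we may assume that
$$p_i=x_i^{d_i}+(\text{terms of total degree}<d_i).$$
Polynomials of this shape define a finite relative complete intersection over any base. Here they define a finite syntomic scheme $Z'$, which contains $Z$ as an open and closed subscheme because $I=(p_1,\dots,p_N)+I^2$. The linear homotopy from $p_i$ to $x_i^{d_i}-1$ preserves the shape and connects $Z'$ to a multiple of $e$. So $Z$ becomes invertible.

By Step 1, $\mM^{\mathrm{gp}}$ is obtained from $\mM$ by universally inverting $e$. The functor $M$ is a symmetric monoidal left adjoint. Hence $M(\mM^{\mathrm{gp}})\simeq M(\mM)[e^{-1}]$, which is a sequential colimit of copies of $M(\mM)$.

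\emph{Step 2: $\mM$ is motivically equivalent to a filtered colimit of smooth varieties.} Let $H_{d,N}$ be the Hilbert scheme of local complete intersections of length $d$ in $\bP^n\times\bA^N$. It is quasi-projective. It is smooth, because the obstructions lie in $H^1$ of the normal bundle of a finite scheme. We claim that $\colim_N\coprod_dH_{d,N}\to\mM$ is a motivic equivalence.

It suffices to check this after pulling back along a section $Z\in\mM(U)$ with $U$ affine. The pullback is the presheaf of maps $x:Z\to\bA^\infty$ for which $Z\to U\times\bP^n\times\bA^\infty$ is a closed immersion. Choose a closed immersion $j:Z\to\bA^N_U$ with $N\ge1$. The homotopy $(1-t)x+t(0,x)$, where $0$ has $N$ coordinates, connects $x$ to $(0,x)$. The homotopy $(tj,(1-t)x)$ connects $(0,x)$ to $(j,0)$. Both preserve the condition on $x$, so the pullback is $\bA^1$-homotopy equivalent to $U$.
\end{proof}

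\begin{proof}[Proof of Theorem \ref{wilson}]
Fix $\bF$. For a compact motive $N$ let $\chi_{m,q}(N)$ be the dual of the $\bF$-vector space $[N,\bF(q)[m]]$. This is a homological functor. It extends to a homological functor on $\DM$ that preserves filtered colimits. The extension vanishes on $(q+1)$-effective motives, since it vanishes on all shifts of their compact generators.

Let $m>2q$. Then $\chi_{m,q}$ vanishes on the motives of smooth varieties. By Lemma \ref{smooth} it vanishes on $N=M(W_n)$, and hence on $N/f_{q+1}N$. Write $C_j=C_j(W_n)$. We have
$$\chi_{m,q}(s_jN)\cong\bigoplus_iH_i(C_j\otimes\bF)\otimes H^{m-2j-i,\,q-j}(\bC;\bF)^\vee,$$
and only the terms with $i\ge m-2q>0$ can be nonzero.

We show by induction on $q$ that $H_i(C_q\otimes\bF)=0$ for $i>0$. The induction hypothesis gives $\chi_{m+1,q}(N/f_qN)=0$. So both outer terms vanish in the exact sequence
$$\chi_{m+1,q}(N/f_qN)\to\chi_{m,q}(s_qN)\to\chi_{m,q}(N/f_{q+1}N).$$
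The middle term is $H_{m-2q}(C_q\otimes\bF)$, which completes the induction.

Together with Lemma \ref{below} this shows that $C_q\otimes\bF$ is concentrated in degree $0$ for every $\bF$. So $C_q$ has homology only in degrees $0$ and $-1$. By Remark \ref{homology} and Lemma \ref{below} these homology groups are homology groups of $\Omega^\infty\Sigma^{2n}\MU$, and hence are finitely generated. Therefore $C_q$ is a finite free group in degree $0$, and $W_n$ is even.

For a free module $F$, the space $W_F$ is the filtered colimit of finite products of spaces $W_n$. Only finitely many factors contribute to each weight, so $W_F$ is even. The assertion on Betti realization passes from $W_n$ to finite products and to filtered colimits.
\end{proof}

\end{document}
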